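\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\R{{\mathbb R}}\def\C{{\mathbb C}}
\def\N{{\mathbb N}}\def\P{{\mathbb P}}\def\T{{\mathbb T}}\def\A{{\mathbb A}}
\def\E{{\mathbb E}}
\def\ee{{\mathbf e}}
\def\calA{{\mathcal A}}\def\calB{{\mathcal B}}\def\calC{{\mathcal C}}
\def\calK{{\mathcal K}}\def\calL{{\mathcal L}}\def\calM{{\mathcal M}}
\def\calP{{\mathcal P}}\def\calQ{{\mathcal Q}}\def\calR{{\mathcal R}}
\def\calS{{\mathcal S}}
\def\grM{{\mathfrak M}}\def\grS{{\mathfrak S}}
\def\eps{\varepsilon}
\def\d{{\,{\rm d}}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\vol}{vol}
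\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[Manin's conjecture for certain blow-ups]{Manin's conjecture for certain blow-ups in quasi-polynomially many variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjectures of Manin and Peyre for blow-ups of projective space along smooth complete intersections that meet transversally. Suppose that there are boundedly many defining forms, of degree at most $d$, and that each centre has one equation of bounded degree. Then $d^{O(\log d)}$ variables suffice. The main tool is an estimate for exponential sums over arbitrary non-singular forms. It saves any fixed power in $d^{O(\log d)}$ variables, where Weyl differencing needs exponentially many.
\end{abstract}

\maketitle

\section{Introduction}

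We count rational points of bounded height on a family of Fano varieties of arbitrary Picard rank, built from non-singular forms of large degree $d$. The forms need not have any special shape. Nevertheless the number of variables required grows like $d^{O(\log d)}$, rather than exponentially.

For $1\le j\le s$ let $r_j\ge2$, and let $F_{j,1},\dots,F_{j,r_j}\in\Z[x_1,\dots,x_n]$ be forms of degrees $2\le d_{j,1}\le\dots\le d_{j,r_j}\le d$. They cut out $Y_j\subset\P^{n-1}_\Q$. Put
\[
R=r_1+\dots+r_s,\qquad e_j=d_{j,1},\qquad e=\max_je_j .
\]
We impose the following transversality condition.
\begin{itemize}
\item[(T)] For each non-empty $J\subset\{1,\dots,s\}$, the gradients of the $F_{j,i}$ with $j\in J$ are linearly independent at every complex point of $\bigcap_{j\in J}Y_j$.
\end{itemize}
Let $\pi:X\to\P^{n-1}$ be obtained by blowing up $Y_1$ and then, in turn, the strict transforms of $Y_2,\dots,Y_s$. Let $U\subset X$ be the inverse image of the open set $F_{1,1}\cdots F_{s,1}\neq0$. For a place $v$ of $\Q$ write $|x|_v=\max_i|x_i|_v$ and
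\[
\delta_{j,v}(x)=\max_i\frac{|F_{j,i}(x)|_v}{|x|_v^{d_{j,i}}},\qquad
h_v(x)=|x|_v^n\prod_{j=1}^s\delta_{j,v}(x)^{r_j-1}.
\]
Then $H=\prod_vh_v$ is an anticanonical height on $U(\Q)$. For primitive $x\in\Z^n$ it equals
\[
H(x)=h_\infty(x)\prod_{j=1}^s\gcd\bigl(F_{j,1}(x),\dots,F_{j,r_j}(x)\bigr)^{1-r_j}.
\]
Write $N_{U,H}(B)$ for the number of points of $U(\Q)$ of height at most $B$. The leading constant involves the densities
\[
\sigma_\infty=\vol\{x\in\R^n:h_\infty(x)\le1\},\qquad
\sigma_p=\int_{|x|_p=1}h_p(x)^{-1}\d x,
\]
and the polytope
\[
\calP=\Bigl\{t\in\R_{\ge0}^s:\ nt_j\le e_j\Bigl(1+\sum_l(r_l-1)t_l\Bigr)\text{ for all }j\Bigr\}.
\]

\begin{theorem}\label{thm1}
There is an absolute constant $C$ with the following property. If {\rm(T)} holds and
\begin{equation}\label{nlarge}
n\ge\exp\bigl(CeR^2(\log 2d)^2\bigr),
\end{equation}
then, as $B\to\infty$,
\[
N_{U,H}(B)\sim\tfrac12\vol(\calP)\,\sigma_\infty\prod_p\bigl((1-p^{-1})^s\sigma_p\bigr)\,B(\log B)^s .
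\]
\end{theorem}

For example, the theorem applies to the blow-up along any smooth intersection of a cubic with a hypersurface of degree $d\geq3$, once $n\ge d^{C'\log d}$. When $e$ and $R$ grow with $d$, the proof requires only $\exp(o(d))$ variables as long as $eR^2=o(d)$; see Remark \ref{subexp}. Some closed subset must be removed, because the fibre of $\pi$ above a rational point of $Y_j$ has $\gg B^{r_j/(r_j-1)}$ points of height at most $B$.

Manin's conjecture \cite{FMT} predicts the order of growth $B(\log B)^{\operatorname{rank}\Pic X-1}$ on a Fano variety, and Peyre \cite{Pey} predicts the constant. Over $\Q$, the circle method has confirmed this for arbitrary non-singular equations when the dimension is exponential in the degree. Birch \cite{Bir} needs $n>(d-1)2^d$ for a hypersurface, and Browning and Heath-Brown \cite{BHB} treat complete intersections of differing degrees. In Picard rank two, Schindler \cite{Sch} handles smooth hypersurfaces of bidegree $(d_1,d_2)$ in $\P^{n_1-1}\times\P^{n_2-1}$, for $d_1,d_2\ge2$ and $\min(n_1,n_2)>1+3\cdot2^{d_1+d_2}d_1d_2$. Diao and Wurzinger \cite{DW} have recently lowered Birch's condition for the Hasse principle to $n\ge2^{d+1}-3$. Polynomial bounds are known for diagonal equations, as in the work of Blomer and Br\"udern \cite{BB}, and over $\mathbb F_q(t)$ with $q$ and the characteristic large, by work of Hase-Liu \cite{HL}.

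Chambert-Loir and Tschinkel \cite{CLT} proved the conjecture for blow-ups of projective space along a smooth hypersurface in a hyperplane. Their method uses the action of a vector group, which is not available for our centres. When $s=1$ and $r_1=2$, our $X$ is the hypersurface $y_1F_{1,2}(x)=y_2F_{1,1}(x)$ in a $\P^1$-bundle over $\P^{n-1}$. It is thus a twisted relative of the hypersurfaces in \cite{Sch}. In general we obtain the following.

\begin{theorem}\label{thmManin}
Assume {\rm(T)} and \eqref{nlarge}. Then $X$ is a smooth Fano variety of Picard rank $s+1$, and Manin's conjecture holds for $U$ with Peyre's constant. Moreover, the points of $U(\Q)$, ordered by $H$, are equidistributed in $X(\A_\Q)$ for the Tamagawa measure.
\end{theorem}

The difficulty is that for $x$ of size $P$ the greatest common divisors in $H(x)$ can be as large as $P^e$, and every range contributes to the main term. We must therefore solve congruences of degree $d$ in boxes whose side is the $e$-th root of the modulus. This is done by a new Weyl-type inequality, Theorem \ref{thmWeyl}. For a single non-singular form in $\exp(CK(\log2d)^2)$ variables it saves $P^K$ on the minor arcs. An \emph{equation} of degree $d$ would need $K$ of size $d$. We therefore do not lower the number of variables in the theorems of Birch or Schindler themselves.

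The proof of Theorem \ref{thmWeyl} uses no differencing. We restrict the phase to a random plane, as in low-degree testing \cite{RS}, and average over the coefficients of the restriction, as Mordell \cite{Mor} did for complete sums. We then have to show that these coefficients have almost maximal entropy. For this we iterate a comparison between the values and the coefficients of a polynomial on a line. Its linear case is the trivial bound in the entropy form of the arithmetic Kakeya problem \cite{GR}. Each iteration halves the degree on average. The linear problem left at the end is solved by a version of the determinant method of Bombieri and Pila \cite{BP}, in which small quantities are multiplied together as in the work of Coppersmith \cite{Cop}.

Sections 2 and 3 contain the geometry and the comparison with Peyre's constant. The analytic results are stated in section 4 and proved in sections 5 to 8. Theorem \ref{thm1} is deduced from them in section 9.

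We write $\ee(t)=\exp(2\pi it)$ and $\T=\R/\Z$. For a real vector, $|x|$ is the maximum norm, while $\|x\|$ and $\|x\|_2$ are the distances to the integer lattice in the maximum and Euclidean norms. The symbol $\E$ denotes an average. Implied constants may depend on the forms, the weights and all fixed parameters, but never on the frequencies.

\section{Geometric preliminaries}

In this section we assume (T) and $n>Rd$. Let $L$ be the pull-back to $X$ of the hyperplane class, and let $E_j=\pi^{-1}(Y_j)$.

\begin{lemma}\label{geo1}
The variety $X$ is smooth and Fano. Its geometric Picard group is freely generated by $L,E_1,\dots,E_s$, and $-K_X=nL-\sum_j(r_j-1)E_j$.
\end{lemma}

\begin{proof}
Each $Y_j$ is a smooth complete intersection of positive dimension, hence geometrically irreducible. By (T) all the successive centres are smooth, and $X$ is the fibre product over $\P^{n-1}$ of the blow-ups along the individual $Y_j$. Smoothness and the descriptions of the Picard group and of $K_X$ follow from \cite[Theorem II.8.24 and Exercise II.8.5]{Har}.

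The forms $x^aF_{j,i}$ of degree $d$ generate the ideal sheaf of $Y_j$. They embed $X$ in a product of $s+1$ projective spaces whose hyperplane classes pull back to $L$ and the $dL-E_j$. The class $-K_X$ is a combination of these with positive coefficients, so it is ample.
\end{proof}

\begin{lemma}\label{geo2}
The effective cone of $X$ is generated by the classes $E_j$ and $e_jL-E_j$.
\end{lemma}

\begin{proof}
These classes are effective, and the cone they generate contains $L$. Any prime divisor other than the $E_j$ is the strict transform of a hypersurface $G=0$. Its class is $aL-\sum m_jE_j$, where $a=\deg G$ and $m_j$ is the multiplicity of $G$ along $Y_j$. Let $I_j=(F_{j,1},\dots,F_{j,r_j})$. Powers of a prime complete intersection ideal are primary, so $G\in\bigcap_jI_j^{m_j}$.

The $F_{j,i}$ form a homogeneous regular sequence, so $\Q[x]$ is flat over the polynomial ring they generate. Hence $\bigcap_j I_j^{m_j}=\prod_j I_j^{m_j}$, as for monomial ideals in disjoint variables. Thus $a\ge\sum e_jm_j$, which proves the lemma.
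\end{proof}

For a system $F=(F_1,\dots,F_R)$ of integral forms, define $\rho(F)$ to be the least codimension in $\C^n$ of a locus $\nabla G=0$. Here $G$ runs over the non-trivial rational linear combinations of forms $F_i$ of one and the same degree.

\begin{lemma}\label{geo3}
The system of all the $F_{j,i}$ satisfies $\rho(F)\ge n-R+1$.
\end{lemma}

\begin{proof}
We may exchange one of the $R$ forms for $G$. By Euler's identity and (T), the cone $\nabla G=0$ meets the zero locus of the other $R-1$ forms only at the origin. So its dimension is at most $R-1$.
\end{proof}

\section{Interpretation of the leading constant}

We shall prove Theorem \ref{thm1} with local conditions. Fix a semialgebraic set $\calK\subset\R^n$ stable under $\R^*$, an integer $M\ge1$ and a vector $x_0\in\Z^n$. Define $\sigma_\infty'$ and $\sigma'_p$ like $\sigma_\infty$ and $\sigma_p$, with the extra conditions $x\in\calK$ and $x\in x_0+M\Z_p^n$ respectively.

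\begin{theorem}\label{thmlocal}
Assume {\rm(T)} and \eqref{nlarge}. The number of primitive $x\in\calK\cap\Z^n$ with $x\equiv x_0\bmod M$ that represent a point of $U$ of height at most $B$ is
\[
\Bigl(\vol(\calP)\,\sigma'_\infty\prod_p\bigl((1-p^{-1})^s\sigma'_p\bigr)+o(1)\Bigr)B(\log B)^s .
\]
The product converges absolutely.
\end{theorem}

Each rational point has two primitive representatives, so this contains Theorem \ref{thm1}.

\begin{proof}[Proof of Theorem \ref{thmManin}]
The variety $X$ is rational, and the Galois action on its Picard group is trivial. Hence $\Br X=\Br\Q$ and $\beta(X)=1$. Peyre's constant is therefore $\alpha(X)\tau(X(\A_\Q))$, where
\[
\tau=\omega_\infty\times\prod_p(1-p^{-1})^{s+1}\omega_p
\]
and the $\omega_v$ are the local Tamagawa measures.

By definition, $\alpha(X)$ is $s+1$ times the volume of the part of the dual effective cone on which $-K_X$ is at most $1$. By Lemmas \ref{geo1} and \ref{geo2} this part is
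\[
\Bigl\{(z,t)\in\R^{1+s}:0\le t_j\le e_jz,\ \ \lambda:=nz-\sum_j(r_j-1)t_j\le1\Bigr\}.
\]
In the coordinates $(\lambda,t)$ it is given by $0\le\lambda\le1$ and $t\in\lambda\calP$. Thus $\alpha(X)=\vol(\calP)/n$.

The generating sections in the proof of Lemma \ref{geo1} define an adelic metric on $\mathcal O(E_j)$ for which the canonical section has norm $\delta_{j,v}$. The resulting metric on $-K_X$ has height $H$. On the chart $x=(1,u)$, away from the $E_j$, it gives $\omega_v=\d u/h_v(1,u)$. The function $h_v$ is homogeneous of degree $n$. Substituting $x=x_1(1,u)$ and integrating over $x_1$, we obtain
\[
\omega_\infty(X(\R))=\tfrac n2\,\sigma_\infty,\qquad \omega_p(X(\Q_p))=(1-p^{-1})^{-1}\sigma_p .
\]
So the densities are finite and positive, and the constant in Theorem \ref{thm1} is Peyre's.

The same computation applies to the inverse image in $X(\A_\Q)$ of any subset of $\P^{n-1}(\A_\Q)$ defined by a semialgebraic condition and a congruence condition. By Theorem \ref{thmlocal}, every weak limit of the normalised counting measures has the same image under $\pi$ as the normalised measure $\tau$. Both measures then vanish on the set of adelic points with some component in some $E_j$. Off this set $\pi$ is injective, so the two measures agree.
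\end{proof}

\section{Statement of the circle method ingredients}

In sections 4 to 8, $F=(F_1,\dots,F_R)$ is any system of integral forms in $n$ variables, of degrees $2\le d_i\le d$. Fix $w\in C_c^\infty(\R^n)$ and a residue class $x_0\bmod M$. For $\alpha\in\T^R$ and $P\ge1$ put
\[
S(\alpha)=\sum_{x\equiv x_0\bmod M}w(x/P)\,\ee(\alpha\cdot F(x)),\qquad
\calQ(\alpha)=\min_{q\in\N}\ \max\Bigl\{q,\ \max_iP^{d_i}\|q\alpha_i\|\Bigr\}.
\]

\begin{theorem}\label{thmWeyl}
There is an absolute constant $C_0$ such that, if $K\ge1$ and
\begin{equation}\label{rank}
\rho(F)\ge\exp\bigl(C_0KR(\log2d)^2\bigr),
\end{equation}
then $S(\alpha)\ll P^n\min\{P,\calQ(\alpha)\}^{-K}$.
\end{theorem}

From this we deduce a result on congruences to large moduli. For $\mathbf q\in\N^R$, let $\varpi(\mathbf q)$ be the Haar measure of the set of $x\in\widehat\Z^n$ with $x\equiv x_0\bmod M$ and $q_i\mid F_i(x)$ for all $i$.

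\begin{theorem}\label{thmcong}
Let $e\ge2$, and assume \eqref{rank} with $K=eR+2$.

{\rm(i)} Let $P\ge1$, and let $\kappa_i>0$ satisfy $q_i\le\kappa_iP^{\min(e,d_i)}$ for all $i$. Then
\[
\#\{x\in\Z^n:|x|\le P,\ q_i\mid F_i(x),\ |F_i(x)|\le\kappa_iP^{d_i}\text{ for all }i\}\ll P^n\prod_i\frac{\kappa_i}{q_i}.
\]

{\rm(ii)} One has $\varpi(\mathbf q)\ll(q_1\cdots q_R)^{-1}$. Let $\calR\subset\R^n$ be bounded and Jordan measurable, and suppose that $q_i\le P^{\min(e,d_i)}/T$ for all $i$. Then the number of $x\in P\calR\cap\Z^n$ with $x\equiv x_0\bmod M$ and $q_i\mid F_i(x)$ for all $i$ is
\[
P^n\Bigl(\vol(\calR)\,\varpi(\mathbf q)+o\bigl((q_1\cdots q_R)^{-1}\bigr)\Bigr)
\]
as $T\to\infty$, uniformly in $P$ and $\mathbf q$.
\end{theorem}

\section{Small fractional parts}

The first lemma says that on a dense set of lattice points, many forms of degree $D$ cannot all behave like polynomials of lower degree.

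\begin{lemma}\label{lemdet}
Let $1\le D\le d$ and $t\in\N$, and put $\rho=30d^2t$. Let $G_1,\dots,G_\rho\in\Q[z_1,\dots,z_\rho]$ be forms of degree $D$ with no common zero in $\C^\rho\setminus\{0\}$. Let $\calB\subset\{1,\dots,Z\}^\rho$. Call a function $\phi:\calB\to\Z$ \emph{flat} if it differs by at most $Z^{-180d^3}$ on $\calB$ from a real polynomial of degree less than $D$. Suppose that each $G_j$ agrees on $\calB$ with a rational linear combination of two flat functions. Then
\[
\#\calB\ll_{d,t}Z^{\rho-t}.
\]
\end{lemma}

\begin{proof}
We may assume that $Z$ is large. If $D=1$, flat functions are constant and $\#\calB\le1$. So let $D\ge2$. Write the $2\rho$ flat functions as $\phi_l=\theta_l+\epsilon_l$, with $\deg\theta_l<D$ and $|\epsilon_l|\le Z^{-180d^3}$. After subtracting integral polynomials, we may assume that the coefficients of $\theta_l$ lie in $[0,1)$. Each $G_j$ is now a rational combination of the $\phi_l$, plus a rational polynomial of degree less than $D$.

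Let $\mathcal V_T$ be the $\Q$-span of the functions $z^a\phi^b$ on $\calB$ with $|a|+(D-1)|b|\le T$. For a multi-index, $|a|$ denotes the sum of its entries. We have $G_j\mathcal V_T\subset\mathcal V_{T+D-1}$. The $G_j$ form a regular sequence, so their ideal contains every form of degree greater than $\rho(D-1)$. By induction on $\nu\ge0$, every rational polynomial of degree at most $\rho D+\nu D$ restricts to an element of $\mathcal V_{\rho D+\nu(D-1)}$. From now on put $T=\rho(2D-1)$. Taking $\nu=\rho$, we see that
\begin{equation}\label{contains}
\mathcal V_T\text{ contains the restrictions of all polynomials of degree at most }T+\rho.
\end{equation}

Next we bound $\dim\mathcal V_T$. Consider the integer matrix whose columns are the generators $z^a\phi^b$ of $\mathcal V_T$, evaluated on $\calB$. Expand each generator in powers of the $\epsilon_l$. The terms of degree at least $t$ in the $\epsilon_l$ are $O(Z^{T-180d^3t})=O(Z^{-2T})$. The remaining terms are $O(Z^T)$, and they lie in a real vector space of dimension at most
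\[
J=\binom{T+\rho}{\rho}\binom{2\rho+t}{t}.
\]
Expand a minor of order $2J$ multilinearly in its columns. A term with more than $J$ columns from that space vanishes. So the minor is $O(Z^{TJ-2TJ})$, and being an integer it is zero. Hence $\dim\mathcal V_T<2J$.

Put $T'=T+\rho=2\rho D$. Then
\[
\binom{T'+\rho}{\rho}\ge\Bigl(1+\frac1{2D}\Bigr)^\rho\binom{T+\rho}{\rho}\ge\exp(10dt)\binom{T+\rho}{\rho},
\]
while
\[
\binom{T'+\rho-t}{\rho-t}\ge(5d)^{-t}\binom{T'+\rho}{\rho},\qquad\binom{2\rho+t}{t}\le(270d^2)^t .
\]
Since $\exp(10d)\ge2700d^3$, it follows that
\begin{equation}\label{dimV}
\dim\mathcal V_T<\binom{T'+\rho-t}{\rho-t}.
\end{equation}

Finally, take the standard monomials of the ideal of $\calB$ for some monomial order. There are $\#\calB$ of them, they are linearly independent on $\calB$, their exponents are less than $Z$, and any divisor of one is again standard. Suppose that one of them had $\rho-t$ exponents at least $T'$. Then all monomials of degree at most $T'$ in these $\rho-t$ variables would be standard, contradicting \eqref{contains} and \eqref{dimV}. So each has at least $t$ exponents below $T'$, and the lemma follows.
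\end{proof}

Now let $x$ and $u$ be vectors of $n_1$ and $n_2$ variables. For $c$ in a set of at most $N$ indices, let $G_c(x;u)\in\Z[x,u]^{n_3}$ be bihomogeneous of bidegree $(a_c,b_c)$, with $1\le a_c+b_c\le d$. We say that this system has \emph{rank at least $\rho$} if every non-trivial rational combination of vectors $G_c$ of equal total degree has a zero locus of codimension at least $\rho$.

\begin{proposition}\label{propfrac}
Let $A\ge1$ and $0<\eta<1$, and suppose that the system has rank at least $10^6ANd^6/\eta$. Let $P$ be sufficiently large, let $Q,V\ge P^\eta$, and let the $\gamma_c$ be real. Suppose that
\[
\Bigl\|\sum_c\gamma_cG_c(x;u)\Bigr\|\le Q^{-1}
\]
on a set $\calA$ of at least $P^{n_1-A}V^{n_2}$ integer points with $|x|\le P$ and $|u|\le V$. Then there is a positive integer $q\le P^\eta$ with
\[
\|q\gamma_c\|\le P^\eta Q^{-1}P^{-a_c}V^{-b_c}\quad\text{for all }c.
\]
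\end{proposition}

\begin{proof}
Put
\[
Z=\lfloor P^{\eta/(2000Nd^4)}\rfloor,\quad E=Z^{400Nd^3},\quad t=\lceil4000ANd^4/\eta\rceil,\quad\rho=30d^2t .
\]
Then $E^{5d}\le P^\eta$ and $Z^t\gg P^{2A}$, and the system has rank at least $\rho$. Let $D$ be the largest total degree, and let $\sum'$ denote summation over the indices of that degree. Assuming only $Q\ge E^4$, we shall find $q\le E$ with
\begin{equation}\label{top}
\|q\gamma_c\|\le E^3Q^{-1}P^{-a_c}V^{-b_c}\qquad(a_c+b_c=D).
\end{equation}
This suffices. Indeed, the remaining indices then satisfy the hypothesis on $\calA$ with $q\gamma_c$ and $QE^{-4}$ in place of $\gamma_c$ and $Q$. We repeat the argument at most $d$ times and multiply the denominators, losing at most $E^{5d}$ in all.

Let $1\le\lambda\le P/Z$ and $1\le\mu\le V/Z$ be powers of two. For the indices of degree $D$ put $\gamma_c'=\lambda^{a_c}\mu^{b_c}\gamma_c$. We claim that
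\begin{equation}\label{claim}
\|q\gamma'\|\le E/Q\quad\text{for some }1\le q\le E .
\end{equation}
Let $\delta=Z^{-181d^3}$, and consider the convex body of points $(q,p)$ with
\[
|q|\le\delta Q,\qquad|q\gamma'-p|\le\delta Z^{-d}.
\]
Its non-zero integer points have $q\ne0$. A symmetric convex body in $\R^\nu$ contains at least $2^{-\nu}$ times its volume in integer points \cite[Chapter III]{Cas}. So ours contains at least $QZ^{-364Nd^3}$ of them. If they lie on a line, they include the first $Q/E$ multiples of a primitive vector, and that vector gives \eqref{claim}.

Otherwise there are independent points $(q,p)$ and $(q',p')$ in the body, and $qp'-q'p\ne0$. The zero locus of $G=\sum'(qp'_c-q'p_c)G_c$ is a cone of codimension at least $\rho$. So for generic matrices $\Gamma$ and $\Gamma'$, of sizes $(n_1+n_2)\times\rho$ and $\rho\times n_3$, the $\rho$ components of $\Gamma'G(\Gamma z)$ have no common non-trivial zero. Their resultant is a non-zero polynomial of bounded degree in the matrix entries. Hence we may choose $\Gamma$ and $\Gamma'$ with integer entries of size $O(1)$.

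Let $\Lambda(x,u)=(\lambda x,\mu u)$. Averaging over $O(P^{n_1}V^{n_2})$ translates, we find an integer vector $\xi$ for which
\[
\calB=\{z\in\{1,\dots,Z\}^\rho:\ \xi+\Lambda\Gamma z\in\calA\}
\]
has $\gg P^{-A}Z^\rho$ elements. We have
\[
\Gamma'\sum_c\gamma_cG_c(\xi+\Lambda\Gamma z)={\sum}'\gamma'_c\,\Gamma'G_c(\Gamma z)+\theta(z),
\]
where $\theta$ is a vector of real polynomials of degree less than $D$. On $\calB$ this equals $m(z)+O(1/Q)$ for some $m(z)\in\Z^\rho$. Therefore
\[
\phi(z):=qm(z)-{\sum}'p_c\,\Gamma'G_c(\Gamma z)=q\theta(z)+O(\delta),
\]
so the components of $\phi$ are flat. The same holds for the vector $\phi'$ defined using $(q',p')$. But $q'\phi-q\phi'=\Gamma'G(\Gamma z)$, and Lemma \ref{lemdet} gives $\#\calB\ll Z^{\rho-t}$. This is a contradiction for large $P$, and \eqref{claim} is proved.

Apply \eqref{claim} with $\lambda=\mu=1$, and write $\gamma_c=p_c/q+\beta_c$ with $q\le E$ and $|\beta_c|\le E/Q$. We show that $\lambda^{a_c}\mu^{b_c}|\beta_c|\le E/Q$ for all permitted $\lambda$ and $\mu$, doubling one of them at a time. After a doubling, the inductive hypothesis gives the bound $2^dE/Q$. So $\gamma_c'$ lies within $2^dE/Q$ of $\lambda^{a_c}\mu^{b_c}p_c/q$. By \eqref{claim} it also lies within $E/Q$ of a fraction with denominator at most $E$. Since $Q\ge E^4$, the two fractions coincide, and this completes the induction. Taking $\lambda>P/(2Z)$ and $\mu>V/(2Z)$ gives \eqref{top}.
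\end{proof}

\section{Entropy of restrictions to planes}

We write $\Ent$ for Shannon entropy. Besides the chain rule and the fact that conditioning does not increase entropy, we use two standard inequalities. Let $\xi$ and $\xi'$ take values in a finite set $\Omega$. If their laws have total variation distance $\tau$, then
\begin{equation}\label{ent1}
|\Ent(\xi)-\Ent(\xi')|\le\tau\log\#\Omega+\log2 .
\end{equation}
For non-empty $\Omega'\subset\Omega$, conditioning on whether $\xi\in\Omega'$ gives
\begin{equation}\label{ent2}
\Pr(\xi\in\Omega')\log(\#\Omega/\#\Omega')\le\log\#\Omega-\Ent(\xi)+\log2 .
\end{equation}

Let $k\ge1$. For $h=(h_1,\dots,h_k)\in(\Z^n)^k$ write
\[
F_i(x+y_1h_1+\dots+y_kh_k)=F_i(x)+\sum_{1\le|b|\le d_i}C_{i,b}(x;h)\,y^b .
\]
Let $\calC_0$ be the set of pairs $c=(i,b)$ occurring here, and put $W_c=P^{d_i-|b|}V^{|b|}$. Then $C_c\ll W_c$ for $|x|\le P$ and $|h|\le V$. The next result says that the vector $C=(C_c)_{c\in\calC_0}$ has nearly the largest entropy compatible with these bounds.

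\begin{proposition}\label{propent}
Let $A\ge1$ and $0<\eps<1$. Put
\[
N_0=R\binom{k+d}{d},\qquad m=\lceil\log_2(4N_0d^2/\eps)\rceil,\qquad N=N_0\binom{m+d}{d},
\]
and assume that
\begin{equation}\label{rank2}
\rho(F)\ge10^8AN^3d^7/\eps .
\end{equation}
Let $P$ be sufficiently large, and let $V$ be an integer with $P^{1/2}\le V\le P$. Choose $h$ uniformly from the integer vectors with $|h|\le V$. Then for all but at most $P^{n-A}$ of the integer vectors $|x|\le P$,
\[
\Ent\bigl(C(x;h)\bigr)\ge\sum_{c\in\calC_0}\log W_c-\eps\log P .
\]
\end{proposition}

We first set up the iteration. Let $u_0=h,u_1,\dots,u_m$ be independent, with $u_\ell$ uniform on the vectors in $\Z^{kn}$ of norm at most $V_\ell=\lfloor V(\log P)^{-\ell}\rfloor$. Let $\calC_\ell$ be the set of tuples $c=(i,b,j_1,\dots,j_\ell)$ with $(i,b)\in\calC_0$ and
\[
j_0:=|b|\ge j_1\ge\dots\ge j_\ell\ge1 .
\]
Thus $\#\calC_\ell\le N$. For such a tuple put
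\[
j(c)=j_\ell,\qquad W_c=W_{i,b},\qquad\omega_c=(j_0\cdots j_{\ell-1})^{-1}.
\]
Let $C_c$ be the part of $C_{i,b}(x;u_0+\dots+u_\ell)$ that has degree $j_\nu-j_{\nu+1}$ in $u_\nu$ for $\nu<\ell$, and degree $j_\ell$ in $u_\ell$. Then $C_c\ll W_c$, and
\begin{equation}\label{line}
C_c(x;u_0,\dots,u_{\ell-1},u_\ell+\tau u_{\ell+1})=C_c(x;u_0,\dots,u_\ell)+\sum_{j=1}^{j(c)}\tau^jC_{(c,j)}(x;u_0,\dots,u_{\ell+1}).
\end{equation}
For fixed $x$ and $\calS\subset\calC_\ell$ define the deficiency
\[
\Delta_\ell(\calS)=\sum_{c\in\calS}\log W_c-\Ent\bigl((C_c)_{c\in\calS}\mid u_{<\ell}\bigr),
\]
where $u_{<\ell}=(u_0,\dots,u_{\ell-1})$. Finally put
\[
D_\ell=\int_0^1\Delta_\ell(\{c\in\calC_\ell:\omega_c>\sigma\})\d\sigma .
\]
We have to bound $D_0=\Delta_0(\calC_0)$.

\begin{lemma}\label{lemstep}
For $|x|\le P$ and $0\le\ell<m$ one has $D_\ell\le D_{\ell+1}+O(1)$.
\end{lemma}

\begin{proof}
Order $\calC_\ell$ so that $\omega_c/j(c)$ is non-increasing. The subscript $<c$ will refer to all earlier indices. Let $B_c=(C_{(c,1)},\dots,C_{(c,j(c))})$, and put
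\[
\delta_c=\log W_c-\Ent(C_c\mid C_{<c},u_{<\ell}),\qquad
\delta_c'=j(c)\log W_c-\Ent(B_c\mid B_{<c},u_{\le\ell}).
\]
The chain rule gives $\Delta_\ell(\calS)\le\sum_{c\in\calS}\delta_c$ for every $\calS$. Each index $(c,j)$ has weight $\omega_c/j(c)$, so the sets occurring in $D_{\ell+1}$ correspond to initial segments of our order. For these the chain rule is an equality. Hence
\begin{equation}\label{DD}
D_\ell\le\sum_c\omega_c\delta_c,\qquad D_{\ell+1}=\sum_c\frac{\omega_c}{j(c)}\,\delta'_c .
\end{equation}

Write $C_c^\tau$ for the left side of \eqref{line}. Given $u_{\le\ell}$, the block $B_c$ is determined by the values $C^\tau_c$ for $1\le\tau\le j(c)$, and $B_{<c}$ determines each $C^\tau_{<c}$. Therefore
\[
\Ent(B_c\mid B_{<c},u_{\le\ell})\le\sum_{\tau=1}^{j(c)}\Ent(C^\tau_c\mid C^\tau_{<c},u_{<\ell}).
\]
The vector $u_\ell+\tau u_{\ell+1}$ is independent of $u_{<\ell}$, and its law is within $O(1/\log P)$ of that of $u_\ell$. All our random variables take $P^{O(1)}$ values. By \eqref{ent1}, each term on the right is $\Ent(C_c\mid C_{<c},u_{<\ell})+O(1)$. So $\delta'_c\ge j(c)\delta_c-O(1)$, and the lemma follows from \eqref{DD}.
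\end{proof}

Let $\calL=\{c\in\calC_m:j(c)=1\}$ and $u=u_{<m}$. For $c\in\calL$ we have $C_c=G_c(x;u)\cdot u_m$. Here $G_c$ is bihomogeneous of bidegree $(d_i-|b|,|b|-1)$, and hence of total degree $d_i-1$.

\begin{lemma}\label{lemrank}
The system $(G_c)_{c\in\calL}$ has rank at least $\rho(F)$.
\end{lemma}

\begin{proof}
Write $u_\nu=(u_{\nu,1},\dots,u_{\nu,k})$. For $c\in\calL$, the polynomial $C_c$ is the coefficient of $y^b\tau_m\prod_{\nu<m}\tau_\nu^{j_\nu-j_{\nu+1}}$ in $F_i(x+\sum_{\nu,l}\tau_\nu y_lu_{\nu,l})$. Substitute $x=\sigma_0z$ and $u_{\nu,l}=\sigma_{\nu,l}z$ for $\nu<m$, where $z\in\C^n$ and the $\sigma$'s are scalars. The block of $G_c$ that multiplies $u_{m,l}$ becomes $\varphi_{c,l}(\sigma)\nabla F_i(z)$. Here $\varphi_{c,l}(\sigma)$ is the coefficient of $y^b\prod_{\nu<m}\tau_\nu^{j_\nu-j_{\nu+1}}$ in
\[
y_l\Bigl(\sigma_0+\sum_{\nu<m}\sum_{l'}\sigma_{\nu,l'}\tau_\nu y_{l'}\Bigr)^{d_i-1}.
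\]
It is a non-zero polynomial whenever $b_l\ge1$. For fixed $i$ and $l$, different indices $c$ give polynomials with no monomial in common.

Take a non-trivial rational combination $\sum\lambda_cG_c$ of vectors of equal total degree. Choose $c$ with $\lambda_c\ne0$, and then $l$ with $b_l\ge1$. For a suitable rational $\sigma\ne0$, the $l$-th block of the combination becomes $\nabla G(z)$, where $G$ is a non-trivial combination of forms $F_i$ of equal degree. So the zero locus of the combination meets a linear subspace in a set of codimension at least $\rho(F)$ in that subspace. The zero locus is a cone, so its own codimension is at least $\rho(F)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propent}]
The mean of $j-1$ over $1\le j\le j(c)$ is $(j(c)-1)/2$. So $\sum_{c\in\calC_\ell}\omega_c(j(c)-1)$ is halved at each step, and
\[
\sum_{c\in\calC_m\setminus\calL}\omega_c\le2^{-m}N_0d\le\frac{\eps}{4d}.
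\]
Each $C_c$ takes $O(W_c)$ values, and $W_c\le P^d$. Hence for $\calS\subset\calC_m$ we have
\[
\Delta_m(\calS)\le\Delta_m(\calL)+\#(\calS\setminus\calL)\,d\log P+O(1).
\]
Together with Lemma \ref{lemstep} this gives
\begin{equation}\label{D0}
D_0\le\Delta_m(\calL)+\tfrac14\eps\log P+O(1).
\end{equation}

Put $Q=V_m$. Let $\Psi\ge0$ be a Schwartz function on $\R^{kn}$ which is at least $1$ on $[-2,2]^{kn}$ and whose Fourier transform is supported in $[-1,1]^{kn}$. Given $x$ and $u$, the number of $u_m$ for which $(C_c)_{c\in\calL}$ takes a prescribed value is at most
\[
\sum_{\substack{v\in\Z^{kn}\\ G_c\cdot v=0\ (c\in\calL)}}\Psi(v/Q)
=\int_{\T^\calL}\sum_v\Psi(v/Q)\,\ee\Bigl(v\cdot\sum_c\gamma_cG_c\Bigr)\d\gamma .
\]
By Poisson summation this is $O(Q^{kn}\meas\mathfrak N(x,u))$, where $\mathfrak N(x,u)$ is the set of $\gamma\in\T^\calL$ with $\|\sum_c\gamma_cG_c(x;u)\|\le1/Q$. Jensen's inequality now yields
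\begin{equation}\label{jensen}
\Ent\bigl((C_c)_{c\in\calL}\mid u\bigr)\ge-\log\E_u\meas\mathfrak N(x,u)-O(1).
\end{equation}

Apply Proposition \ref{propfrac} with $\eta=\eps/(12N)$ and with $A'=A+Nd+1$ in place of $A$. This is permitted by \eqref{rank2} and Lemma \ref{lemrank}. The set $\grM$ of those $\gamma$ that satisfy its conclusion has
\[
\meas\grM\le P^\eta\prod_{c\in\calL}\frac{2P^\eta V}{QW_c}\ll P^{3N\eta}\prod_{c\in\calL}W_c^{-1}.
\]
Each $\gamma\notin\grM$ lies in $\mathfrak N(x,u)$ for fewer than $P^{n-A'}V^{mkn}$ pairs $(x,u)$. Therefore
\[
\sum_{|x|\le P}\E_u\meas(\mathfrak N(x,u)\setminus\grM)\le P^{n-A'+1}=P^{n-A-Nd}.
\]
For all but $P^{n-A}$ vectors $x$, the summand is at most $P^{-Nd}\le\prod_{c\in\calL}W_c^{-1}$. For these $x$, \eqref{jensen} gives $\Delta_m(\calL)\le\frac14\eps\log P+O(1)$. The proposition follows from \eqref{D0}.
\end{proof}

\section{Exponential sums}

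In this section $w$ is supported in $[-\frac12,\frac12]^n$, and we put
\begin{equation}\label{params}
\vartheta=\frac1{40R},\qquad k=\lceil400KR\rceil,\qquad\eps=\tfrac18\,80^{-k},\qquad A=2K .
\end{equation}
With these values $N_0\le R(d+1)^k$, $m\ll KR\log2d$ and $N\le N_0(d+1)^m$, the implied constant being absolute. So \eqref{rank} implies \eqref{rank2} once $C_0$ is large enough.

\begin{proposition}\label{propminor}
Assume \eqref{rank2} for the parameters \eqref{params}. If $\calQ(\alpha)>P^{1/4}$, then $S(\alpha)\ll P^{n-K}$.
\end{proposition}

We need a form of Vinogradov's recurrence lemma whose constants do not depend on the dimension.

\begin{lemma}\label{lemrec}
Let $\theta,\theta_0\in\T^\nu$, $Z\ge1$, $Y\ge2Z$ and $\delta\le1/(16Z)$. Suppose that $\|y\theta-\theta_0\|_2\le\delta$ for at least $Y/Z$ of the integers $1\le y\le Y$. Then $\|r\theta\|_2\le16Z^2\delta/Y$ for some $1\le r\le2Z$.
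\end{lemma}

\begin{proof}
Two of these integers differ by some $r\le2Z$. So $r\theta$ is represented by a vector of Euclidean length $\beta\le2\delta$, and we may assume that $\beta>0$. Divide $[1,Y]$ into at most $2Y\beta+r$ progressions of difference $r$, each with at most $1+1/(2\beta)$ terms. Each contains at most $1+2\delta/\beta\le4\delta/\beta$ of our integers. Hence $Y/Z\le8\delta Y+8Z\delta/\beta$, and the bound follows.
\end{proof}

Let $P$ be large and $\calQ(\alpha)>P^{1/4}$. Then there is an index $i$ such that
\begin{equation}\label{minor}
\|r\alpha_i\|>P^{10\vartheta-d_i}\qquad\text{for all }1\le r\le P^{10\vartheta}.
\end{equation}
Otherwise the product of $R$ such denominators would give $\calQ(\alpha)\le P^{1/4}$.

Let $f(x)$ be the summand of $S(\alpha)$, extended by zero to $\Z^n$. Put $Y=\lfloor P^{1/4}\rfloor$ and $P_0=P^{1-2\vartheta}$. Let $q$ and $T$ be positive integers with $M\mid q$ and $qT\le P^\vartheta$, and put $V=\lfloor P_0/(TY)\rfloor$. Then $P^{1/2}\le V\le P$ and $P_0/(2T)\le VY\le P_0/T$. For $h$ as in Proposition \ref{propent} define the plane average
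\[
I(x,h)=\E_{y\in\{1,\dots,Y\}^k}\,f\bigl(x+q(y_1h_1+\dots+y_kh_k)\bigr).
\]

\begin{lemma}\label{lemplane}
Uniformly in $q$ and $T$,
\[
\sum_x|\E_hI(x,h)|^2\le4\eps\sum_x\E_h|I(x,h)|^2+O(P^{n-2K}).
\]
\end{lemma}

\begin{proof}
The points of the plane lie within $kP^{1-\vartheta}$ of $x$, and all belong to one class modulo $M$. In particular $I(x,h)=0$ for $|x|>P$. Expanding $w$ to a sufficiently high fixed order, we find that
\[
|I(x,h)|\ll P^{-K-1}+\sum_a|I_a(C(x;h))|,
\]
where $a$ runs over $O(1)$ multi-indices and
\[
I_a(C)=\E_y\,(y/Y)^a\,\ee\Bigl(\sum_{(i',b)\in\calC_0}\alpha_{i'}q^{|b|}C_{i',b}\,y^b\Bigr).
\]
The vector $C(x;h)$ lies in a box $\Omega$ of integer vectors defined by $|C_c|\le c_1W_c$, with $1\le c_1\ll1$.

Take $i$ as in \eqref{minor}, and put $W=P^{d_i-1}V$. Expanding the square and averaging over the $k$ coordinates $C_{i,b}$ with $|b|=1$ gives
\[
\E_{C\in\Omega}|I_a(C)|^2\le\Bigl(\E_{1\le y,y'\le Y}\min\Bigl\{1,\frac1{W\|q\alpha_i(y-y')\|}\Bigr\}\Bigr)^k .
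\]
Let $Z=P^\vartheta$, and suppose that the inner average exceeds $2/Z$. Then $\|q\alpha_i(y-y')\|\le Z/W$ for a proportion at least $1/Z$ of the pairs. Lemma \ref{lemrec} gives $r\le2Z$ with
\[
\|rq\alpha_i\|\le\frac{16Z^3}{WY}\le32P^{6\vartheta-d_i},
\]
contrary to \eqref{minor}. So the mean square is $O(P^{-k\vartheta})=O(P^{-10K})$.

It follows that the set of $C\in\Omega$ with $|I_a(C)|>P^{-K-1}$ for some $a$ has density at most $1/P$. Let $x$ lie outside the exceptional set of Proposition \ref{propent}. By \eqref{ent2}, the probability that $|I(x,h)|>P^{-K}$ is then at most $2\eps$. Cauchy's inequality gives
\[
|\E_hI(x,h)|^2\le2P^{-2K}+4\eps\,\E_h|I(x,h)|^2 .
\]
The exceptional $x$ contribute $O(P^{n-2K})$.
\end{proof}

The lemma says that the plane averages are not concentrated near their mean. We now show that they would be, for a suitable choice of $q$ and $T$, if $S(\alpha)$ were large.

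\begin{proof}[Proof of Proposition \ref{propminor}]
Let $\mu$ be the measure $P^{-n}|\widehat f(\theta)|^2\d\theta$ on $\T^n$. Its total mass is $O(1)$. For all positive integers $q$ and $T$ put
\[
\mu(q,T)=\mu\{\theta:\|q\theta\|_2\le T/(7P_0)\}.
\]
With $\kappa=2K/\vartheta=80KR$, let $\calM$ be the supremum of $(qT)^{-\kappa}\mu(q,T)$ over all pairs with $M\mid q$. Pairs with $qT>P^\vartheta$ give values $O(P^{-2K})$.

Suppose that $qT\le P^\vartheta$. Let $v\in\Z^n$ be uniform subject to $|v|\le V$, let $y$ be uniform in $\{1,\dots,Y\}$, and put
\[
a(\theta)=\E_v\E_y\,\ee(yv\cdot\theta),\qquad b(\theta)=\E_v|\E_y\,\ee(yv\cdot\theta)|^2 .
\]
By Parseval's identity, Lemma \ref{lemplane} states that
\[
\int|a(q\theta)|^{2k}\d\mu\le4\eps\int b(q\theta)^k\d\mu+O(P^{-2K}).
\]
The function $a$ is real, and $a(\theta)\ge1-2\pi^2V^2Y^2\|\theta\|_2^2$. This is at least $1/2$ when $\|\theta\|_2\le T/(7P_0)$. Hence
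\begin{equation}\label{energy}
\mu(q,T)\le4^{k+1}\eps\int b(q\theta)^k\d\mu+O(P^{-2K}).
\end{equation}

Let $\psi(t)$ be the mean of $\ee(jt)$ over the integers $|j|\le V$. We have $\psi(t)^2\le(1+V^2\|t\|^2)^{-1}$. For $V\|t\|\ge0.26$ this follows from $|\psi(t)|\le(4V\|t\|)^{-1}$. For smaller $\|t\|$, Taylor's formula for the cosine gives $0\le\psi(t)\le1-4V^2\|t\|^2$. Multiplying over the $n$ coordinates, we get $|\E_v\ee(v\cdot\theta)|\le(V\|\theta\|_2)^{-1}$. So
\[
b(\theta)\le\E_{y,y'}\min\Bigl\{1,\frac1{V\|(y-y')\theta\|_2}\Bigr\}.
\]
If $b(q\theta)>2/Z$ with $Z\le P^{1/10}$, then Lemma \ref{lemrec} with $\delta=Z/V$ provides $r\le2Z$ such that
\[
\|rq\theta\|_2\le\frac{16Z^3}{VY}\le\frac{256Z^3T}{7P_0}.
\]
Split the integral in \eqref{energy} into the ranges $2/Z<b(q\theta)\le4/Z$, for $Z=4,8,16,\dots$ up to $P^{1/10}$. The rest of the integral is $O(P^{-k/10})$. As $k\ge4\kappa+2$, we obtain
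\begin{align*}
\int b(q\theta)^k\d\mu&\le\sum_Z(4/Z)^k\sum_{r\le2Z}\mu(qr,256Z^3T)+O(P^{-2K})\\
&\le\calM\sum_Z(4/Z)^k\,2Z\,(512Z^4qT)^\kappa+O(P^{-2K})\\
&\le20^k(qT)^\kappa\calM+O(P^{-2K}).
\end{align*}
By \eqref{energy} and the choice of $\eps$ it follows that $\calM\le\frac12\calM+O(P^{-2K})$. In particular $\mu(M,1)\ll P^{-2K}$.

Choose $w_1\in C_c^\infty(\R^n)$ equal to $1$ on the support of $w$, so that $S(\alpha)=\sum_xf(x)w_1(x/P)$. Outside the set $\|\theta\|_2\le1/(7MP_0)$, the Fourier transform of $x\mapsto w_1(x/P)$ on $\Z^n$ is smaller than any fixed negative power of $P$. Parseval's identity and Cauchy's inequality give
\[
S(\alpha)\ll P^n\mu(M,1)^{1/2}+P^{n-K}\ll P^{n-K}.\qedhere
\]
\end{proof}

\section{Major arcs and proof of Theorems \ref{thmWeyl} and \ref{thmcong}}

For rational $\alpha\in\T^R$ let $\ord\alpha$ be its order. Let $\grS(\alpha)$ be the integral of $\ee(\alpha\cdot F(x))$ over the $x\in\widehat\Z^n$ with $x\equiv x_0\bmod M$. Put $J(\gamma)=\int w(x)\ee(\gamma\cdot F(x))\d x$. We bound these quantities by rescaling, following Birch \cite{Bir}.

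\begin{proof}[Proof of Theorem \ref{thmWeyl}]
After multiplying $P$ by a constant, we may assume that $w$ is supported in $[-\frac12,\frac12]^n$. Let $T=\calQ(\alpha)$. By Proposition \ref{propminor} we may assume that $T\le P^{1/4}$, and by the trivial bound that $T$ is large. Write $\alpha_i=a_i/q+\gamma_iP^{-d_i}$ with $\gcd(q,a)=1$ and $\max\{q,q|\gamma|\}=T$. Apply Poisson summation to each class modulo $qM$. Since $T\le P^{1/2}$, repeated integration by parts disposes of the non-zero frequencies. We get
\begin{equation}\label{major}
P^{-n}S(\alpha)=\grS(a/q)J(\gamma)+O(P^{-K}).
\end{equation}

The same formula holds with $P'=T^2$ and $\alpha'_i=a_i/q+\gamma_i(P')^{-d_i}$ in place of $P$ and $\alpha$. We claim that $\calQ(\alpha')>(P')^{1/4}=T^{1/2}$ at the scale $P'$. Otherwise there would be $q'\le T^{1/2}$ and $a'$ with $|q'\alpha'_i-a'_i|\le T^{1/2}(P')^{-d_i}$. Then $|qa'-q'a|\le2T^{-5/2}<1$, so $a'/q'=a/q$ and $q\mid q'$. This would give $T\le\max\{q',q'|\gamma|\}\le T^{1/2}$, which is absurd.

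Proposition \ref{propminor} at the scale $P'$ now shows that $\grS(a/q)J(\gamma)\ll T^{-2K}$. Inserting this in \eqref{major} proves the theorem.
\end{proof}

\begin{remark}\label{subexp}
Only \eqref{rank2}, with the parameters \eqref{params}, has been used. If $KR=o(d)$, then $k$, $\log N_0$, $m$ and $\log N$ are in turn all $o(d)$. So \eqref{rank} can be replaced by a bound of the shape $\exp(o(d))$. The same then applies to \eqref{nlarge} when $eR^2=o(d)$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thmcong}]
(i) Take $M=1$, and take $w\ge0$ with $w\ge1$ on $[-1,1]^n$. Majorise the condition $|F_i|\le\kappa_iP^{d_i}$ by $\Psi(F_i/(\kappa_iP^{d_i}))$, where $\Psi\ge0$ is a Schwartz function whose Fourier transform is supported in $[-1,1]$. By Fourier inversion the count is
\[
\ll\prod_i\frac{\kappa_iP^{d_i}}{q_i}\sum_{a_i\bmod q_i}\ \int_{|\alpha_i-a_i/q_i|\le(\kappa_iP^{d_i})^{-1}}|S(\alpha)|\d\alpha .
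\]
Insert the bound $S(\alpha)\ll P^{n-K}+P^n\calQ(\alpha)^{-K}$. The first term contributes $O(P^{n-K})$, which is acceptable because $\prod_i\kappa_i/q_i\ge P^{-eR}$. For the second term, note that the boxes of integration cover each point of $\T^R$ at most $3^R$ times. The set $\calQ(\alpha)\le Z$ has measure $O(Z^{R+1}\prod_iP^{-d_i})$, and $K\ge R+2$. So $\int\calQ(\alpha)^{-K}\d\alpha\ll\prod_iP^{-d_i}$, and (i) follows.

(ii) Let $\mathcal G=\prod_i(q_i^{-1}\Z/\Z)$. The count with the weight $w(x/P)$ is the mean of $S(\alpha)$ over $\mathcal G$, and $\varpi(\mathbf q)$ is the mean of $\grS(\alpha)$ over $\mathcal G$. Letting $P\to\infty$ in Theorem \ref{thmWeyl} gives
\begin{equation}\label{complete}
\grS(\alpha)\ll(\ord\alpha)^{-K}.
\end{equation}
Hence $\sum_{\ord\alpha>Z}|\grS(\alpha)|\ll1/Z$, and $\varpi(\mathbf q)\ll1/\#\mathcal G$.

Since $q_i\le P^{d_i}$, there are $O(Z^{R+1})$ points of $\mathcal G$ with $\calQ(\alpha)\le Z$, for every $Z\ge1$. So those with $\calQ(\alpha)>Z$ contribute $O(P^n(Z^{-1}+P^{-2}))$ to $\sum_{\mathcal G}S(\alpha)$. Now fix $Z$ and let $T>Z$. For $\alpha\in\mathcal G$, the inequality $\|q\alpha_i\|\le ZP^{-d_i}<1/q_i$ forces $q\alpha_i=0$. Thus $\calQ(\alpha)\le Z$ if and only if $\ord\alpha\le Z$. For these finitely many $\alpha$ we have $S(\alpha)=P^n(\grS(\alpha)J(0)+o(1))$.

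Letting first $T$ and then $Z$ tend to infinity proves the assertion with a smooth weight. To finish, approximate the indicator function of $\calR$ from above and below.
\end{proof}

\section{Transition to the anticanonical height and M\"obius inversion}

We now prove Theorem \ref{thmlocal}. By Lemma \ref{geo3} and \eqref{nlarge}, Theorem \ref{thmcong} applies to the system of all the $F_{j,i}$. We also have $n\ge2Rd$, so that $\calP$ is bounded. For a vector $g$ with $s$ positive entries write
\[
[g]=g_1\cdots g_s,\qquad g^r=\prod_jg_j^{r_j},\qquad g^{r-1}=g^r/[g].
\]
For $g\in\N^s$, the notation $g\mid F(x)$ means that $g_j\mid F_{j,i}(x)$ for all $j$ and $i$. Call $x$ \emph{admissible} if $\prod_jF_{j,1}(x)\ne0$. We abbreviate $\delta_{j,\infty}$ to $\delta_j$; these functions are bounded.

\begin{lemma}\label{lemupper}
Let $\ell\in\N$, $g\in\N^s$ and $\kappa\in\R_{>0}^s$. The number of admissible $x\in\Z^n$ with $|x|\le P$, $\ell\mid x$, $g\mid F(x)$ and $\delta_j(x)\le\kappa_j$ for all $j$ is $O(P^n\ell^{-2}\kappa^r/g^r)$. It is zero unless $g_j\le\kappa_jP^{e_j}$ for all $j$.
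\end{lemma}

\begin{proof}
The last assertion holds because $g_j\le|F_{j,1}(x)|$. Write $x=\ell x'$. Then $q_{j,i}=g_j/\gcd(g_j,\ell^{d_{j,i}})$ divides $F_{j,i}(x')$. If there is any such $x$, then $P/\ell\ge1$ and
\[
q_{j,i}\le q_{j,1}\le|F_{j,1}(x')|\le\kappa_j(P/\ell)^{e_j}.
\]
Theorem \ref{thmcong}(i) gives the bound $O((P/\ell)^n\ell^{Rd}\kappa^r/g^r)$, which suffices.
\end{proof}

We sort the primitive admissible $x$ by the vector $g$ with entries $g_j=\gcd_iF_{j,i}(x)$. The height condition then reads
\[
h_\infty(x)\le P_g^n,\qquad\text{where }P_g=(Bg^{r-1})^{1/n}.
\]

\subsection{Points close to a centre}
Let the $\kappa_j\ll1$ be powers of two, and put $\kappa_*=\min_j\kappa_j$. The points with a given $g$ and with $\kappa_j/2<\delta_j(x)\le\kappa_j$ satisfy $|x|^n\ll Bg^{r-1}/\kappa^{r-1}$. By Lemma \ref{lemupper} there are $O(B[\kappa]/[g])$ of them. If there are any, then $G=\max_jg_j$ satisfies
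\[
G\ll\bigl(B(G/\kappa_*)^R\bigr)^{e/n},
\]
and so $G\ll B/\kappa_*$. Summing over $g$ gives $O(B[\kappa]\log^s(2+B/\kappa_*))$.

Let $\kappa_0\le1$ be a power of two. Summing over $\kappa$, we see that the points with $\delta_j(x)\le\kappa_0$ for some $j$ contribute
\begin{equation}\label{cusp}
O\bigl(\kappa_0^{1/2}B(\log B)^s\bigr),
\end{equation}
with an implied constant independent of $\kappa_0$.

\subsection{Points with given greatest common divisors}
Fix $\kappa_0$, and let
\[
\calR=\{x\in\calK\setminus\{0\}:h_\infty(x)\le1,\ \delta_j(x)>\kappa_0\text{ for all }j\}.
\]
This is a bounded semialgebraic set. Let $N_g$ be the number of our points that lie in $P_g\calR$ and have the vector of greatest common divisors $g$. By Lemma \ref{lemupper} we have $N_g\ll B/[g]$, and $N_g=0$ unless $g_j\ll P_g^{e_j}$ for all $j$.

Put $t(g)=(\log g_j/\log B)_j$. The inequalities $g_j\le P_g^{e_j}$ say precisely that $t(g)\in\calP$. Take $T=\log B$, and call $g$ \emph{interior} if $g_j\le P_g^{e_j}/T$ for all $j$. If $g$ is not interior, and either $N_g\neq0$ or $t(g)\in\calP$, then $t(g)$ lies within $o(1)$ of the boundary of $\calP$. The sum of $1/[g]$ over these $g$ is $o((\log B)^s)$.

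Let $g$ be interior. M\"obius inversion gives
\[
N_g=\sum_{\ell\in\N}\sum_{m\in\N^s}\mu(\ell)\mu(m_1)\cdots\mu(m_s)\,N_g(\ell,m).
\]
Here $N_g(\ell,m)$ counts the admissible $x\in P_g\calR$ with $x\equiv x_0\bmod M$, $\ell\mid x$ and $gm\mid F(x)$, the product $gm$ being taken coordinatewise. By Lemma \ref{lemupper},
\[
N_g(\ell,m)\ll P_g^n\,g^{-r}\ell^{-2}[m]^{-2}.
\]
The subset of $\widehat\Z^n$ defined by the same congruences has measure $O(g^{-r}\ell^{-2}[m]^{-2})$. This follows from the substitution $x=\ell x'$ and the bound for $\varpi$.

For fixed $\ell$ and $m$ we may drop admissibility. Indeed, the points with $F_{j,1}(x)=0$ number $O(P_g^ng^{-r}/T)$, by Theorem \ref{thmcong}(i) with the modulus $g_j\lfloor T\rfloor$ for $F_{j,1}$. Theorem \ref{thmcong}(ii) and dominated convergence now give
\[
N_g=P_g^n\bigl(\vol(\calR)\,\nu(g)+o(g^{-r})\bigr),
\]
uniformly for interior $g$. Here $\nu(g)\ll g^{-r}$ is the measure of the set of $x\in\widehat\Z^n$ that are primitive at every prime, satisfy $x\equiv x_0\bmod M$, and have $\min_iv_p(F_{j,i}(x))=v_p(g_j)$ for all $p$ and $j$. Writing $a(g)=g^r\nu(g)$, we arrive at
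\begin{equation}\label{bulk}
\sum_gN_g=\vol(\calR)\,B\sum_{t(g)\in\calP}\frac{a(g)}{[g]}+o\bigl(B(\log B)^s\bigr).
\end{equation}

\subsection{The final summation}
By the Chinese remainder theorem, $a(g)=\prod_pa_p(v_p(g))$ for local factors $a_p:\Z_{\ge0}^s\to\R$. By the definition of $\sigma_p'$ they satisfy
\[
\sum_\lambda a_p(\lambda)p^{-|\lambda|}=\sigma'_p .
\]
The bound for $\varpi$ shows that $a_p(\lambda)\ll1$.

Let $p\nmid M$. Since $r_j\ge2$, we have $a_p(0)=1+O(p^{-2})$. By \eqref{complete}, the set on which $p$ divides $F_{j,1},\dots,F_{j,r_j}$ has measure $p^{-r_j}(1+O(p^{-2}))$. We remove from it the points at which $p\mid x$, or $p^2$ divides all these forms, or $p$ divides all the forms of a second centre. These have measure $O(p^{-r_j-2})$. So $a_p(\lambda)=1+O(p^{-2})$ for $|\lambda|=1$ as well.

Define $b(g)=\prod_pb_p(v_p(g))$ by
\[
\sum_\lambda b_p(\lambda)z^\lambda=\prod_{j=1}^s(1-z_j)\sum_\lambda a_p(\lambda)z^\lambda .
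\]
Then $a(g)=\sum_{g'\mid g}b(g')$. Our estimates give $b_p(0)=1+O(p^{-2})$ and $\sum_{\lambda\neq0}|b_p(\lambda)|p^{-|\lambda|}\ll p^{-2}$. Hence
\[
\sum_g\frac{b(g)}{[g]}=\prod_p\bigl((1-p^{-1})^s\sigma_p'\bigr),
\]
and both sides converge absolutely.

The sum of $1/[g'']$ over those $g''$ with $t(g'g'')\in\calP$ is $O((\log B)^s)$, uniformly in $g'$. For fixed $g'$ it is asymptotic to $\vol(\calP)(\log B)^s$. Dominated convergence gives
\[
\sum_{t(g)\in\calP}\frac{a(g)}{[g]}=\Bigl(\vol(\calP)\prod_p\bigl((1-p^{-1})^s\sigma_p'\bigr)+o(1)\Bigr)(\log B)^s .
\]
Insert this in \eqref{bulk}, add \eqref{cusp}, and let $\kappa_0\to0$. Since $\vol(\calR)\to\sigma'_\infty$, this proves Theorem \ref{thmlocal}, and with it Theorems \ref{thm1} and \ref{thmManin}. \qed

\end{document}
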